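\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\W}{\mathbb W}
\newcommand{\dd}{\mathrm d}\newcommand{\e}{\mathrm e}
\newcommand{\Ent}{\mathrm{Ent}}\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}\newcommand{\PP}{\mathsf P}
\newcommand{\bm}{\mathbf m}\newcommand{\bp}{\mathbf p}\newcommand{\bq}{\mathbf q}
\allowdisplaybreaks

\title{\bf Hypercontractivity and Exponential Ergodicity for the Hyperbolic
$P(\Phi)_2$ Model and for Kinetic Systems with Unbounded Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the hyperbolic $P(\Phi)_2$ model on the two-dimensional torus is
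hypercontractive and converges exponentially fast to its Gibbs measure, in $L^2$
and in relative entropy. This holds for every interaction polynomial bounded from
below, with no smallness condition. The result follows from a dimension-free
theorem for kinetic Langevin equations whose potential satisfies a log-Sobolev
inequality and is semiconvex outside a rare set. No upper bound on the Hessian is
needed. The main step is to show that the semigroup is hyperbounded with a norm
close to one. We obtain this from Girsanov's transform and a single optimal
transport map in space-time.
\end{abstract}

\tableofcontents

\section{Introduction}

The hyperbolic $P(\Phi)_2$ model is the damped wave equation
\begin{equation}\label{SNLW}
\partial_t^2u+\partial_tu+(1-\Delta)u\;+:\!\PP'(u)\!:\;=\sqrt2\,\xi
\qquad\text{on }\R_+\times\T^2 .
\end{equation}
Here $\xi$ is space-time white noise and $\PP$ is a polynomial of even degree with
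positive leading coefficient. The solutions are distributions, and the colons
denote Wick renormalization. The equation was proposed in \cite{RSS}, under the
name of canonical stochastic quantization, as a dynamics with inertia whose
equilibrium is a Euclidean quantum field. Local solutions for renormalized
stochastic wave equations were constructed in \cite{GKO}. Global solutions for
almost every initial datum and the invariance of the Gibbs measure were obtained
in \cite{GKOT,ORT}. Tolomeo \cite{T23} then proved that the Gibbs measure is
ergodic. His argument is qualitative and gives no speed of convergence.

For the parabolic counterpart of \eqref{SNLW}, exponential convergence is known
\cite{TW}, and so is the log-Sobolev inequality in the quartic case \cite{BD}.
For wave equations it is known with spatially regular noise \cite{Ma} and for the
sine-Gordon model on the circle \cite{Seong}. The wave flow does not regularize
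its initial datum, so the usual strong Feller arguments are not available; see
\cite{T20}. To our knowledge, whether \eqref{SNLW} relaxes exponentially fast has
remained open. We answer this question positively.

After a frequency cutoff, \eqref{SNLW} becomes a kinetic Langevin equation
\begin{equation}\label{Lang}
\begin{cases}
\dd X_t=Y_t\,\dd t,\\
\dd Y_t=-\nabla U(X_t)\,\dd t-\gamma Y_t\,\dd t+\sqrt{2\gamma}\,\dd W_t
\end{cases}
\end{equation}
on $\R^{2n}$, with $n$ large. Villani \cite{Vi} proved exponential decay of the
relative entropy for \eqref{Lang} when $\e^{-U}$ satisfies a log-Sobolev
inequality and $\nabla^2U$ is bounded. In \cite{CGMZ} the bound on the Hessian is
traded for a weighted log-Sobolev inequality and growth conditions. The $L^2$
theory is more flexible \cite{DMS,AAMN}, and Cao, Lu and Wang \cite{CLW} obtain
explicit $L^2$ rates from a lower bound on the Hessian. Recently Lu \cite{Lu}
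found the sharp entropy rate for \emph{convex} $U$, and Li and Lu \cite{LL} proved
hypercontractivity in the same setting. None of these results gives an estimate
for \eqref{SNLW} that is uniform in the cutoff. The Hessian of the truncated
potential is unbounded from above, and renormalization sends its infimum to
$-\infty$.

Our strategy comes from the work of Huang, Kopfer, Monmarch\'e and Ren
\cite{HKMR} on kinetic systems with Lipschitz forces. To obtain estimates that are
uniform in the number of particles, they use Girsanov's transform to show that
$\|P_t\|_{L^2\to L^4}$ is \emph{close} to one. This forces a spectral gap, and the
norm then \emph{equals} one at time $2t$. The scheme suits \eqref{SNLW} because it
tolerates a small error, and the configurations where the renormalized potential
is very far from convex are rare. However, the comparison with a reference process
in \cite{HKMR} cannot be repeated, since $:\!\PP'(u)\!:$ is not square integrable.
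We apply Girsanov's transform instead to the stationary process reweighted at its
two endpoints, and we estimate the entropy of this process by optimal transport.

This estimate builds on several earlier ideas. The use of a Brenier map to balance
the velocity covariance against a Jacobian is due to Lu \cite{Lu}, and the passage
from a space-time log-Sobolev inequality to hypercontractivity through a
forward--backward interpolation is due to Li and Lu \cite{LL}. We use one Brenier
map in space-time, as in Serre's compensated integrability \cite{Se}, so that no
transport map has to be differentiated in time. We also transport towards a nearby
measure rather than towards equilibrium, which removes the need for convexity.

\bigskip

Section \ref{sec:main} states the results: Theorem \ref{T1} for \eqref{Lang},
Theorem \ref{T2} for the truncations of \eqref{SNLW}, and Theorem \ref{T3} for
\eqref{SNLW} itself. Section \ref{sec:proofs} contains the proofs.

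\section{Main results}\label{sec:main}

We write $\Ent(\nu|\mu)$ for the relative entropy and $\W_2$ for the
$L^2$-Wasserstein distance. The norms $\|\cdot\|_p$ and $\|\cdot\|_{p\to q}$ are
taken with respect to the invariant measure of the semigroup under discussion. If
$\nu$ is the initial law, then $\nu P_t$ is the law at time $t$.

\subsection{Exponential ergodicity for kinetic SDEs with unbounded Hessian}

Let $\gamma>0$ and $U\in C^\infty(\R^n)$, with $U(x)\to\infty$ as $|x|\to\infty$.
Suppose that $\mu(\dd x)=\e^{-U(x)}\dd x$ is a probability measure and that
$\mu(|\nabla U|^2)<\infty$. Then \eqref{Lang} does not explode, and its semigroup
$P_t$ preserves $\bar\mu=\mu\otimes\mathcal N(0,I_n)$. Our quantitative hypothesis
is the following.

\begin{enumerate}
\item[{\bf(A)}] There is $\rho>0$ such that, for bounded Lipschitz $f$ with
$\mu(f^2)=1$,
\begin{equation}\label{LSI}
\mu(f^2\log f^2)\le\frac2\rho\,\mu(|\nabla f|^2).
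\end{equation}
There are $K\ge\rho$ and a measurable function $F\ge0$ such that, for all
$x,x'\in\R^n$,
\begin{equation}\label{semi}
U(x')\ge U(x)+\nabla U(x)\cdot(x'-x)-K|x'-x|^2-F(x),
\end{equation}
and
\begin{equation}\label{rare}
\mu\big(\e^{16KF/\rho}\big)\le 1.01 .
\end{equation}
\end{enumerate}

\begin{thm}\label{T1}
Assume {\bf(A)} and let $t_*=8000\,(K+\gamma^2)/(\rho\gamma)$. For every $t\ge0$,
with $j=\lfloor t/t_*\rfloor$,
\begin{align}
\|P_t\|_{2\to 2^{j+1}}&=1,\label{hyp}\\
\|P_tg-\bar\mu(g)\|_2&\le2^{-j}\|g-\bar\mu(g)\|_2,\qquad g\in L^2(\bar\mu),\label{L2}\\
\Ent(\nu P_t|\bar\mu)&\le2^{-j}\,\Ent(\nu|\bar\mu),\qquad \nu\ll\bar\mu .\label{ent}
\end{align}
\end{thm}

\begin{rem}
If $\nabla^2U\ge-2K$, then \eqref{semi} and \eqref{rare} hold with $F=0$. So the
upper bound on the Hessian can be dropped from Villani's entropy theorem, and the
rate does not depend on $n$. The rate $\rho\gamma/(K+\gamma^2)$ has the same form
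as the $L^2$ rate of \cite{CLW}. For convex $U$, the choices $K=\rho$ and
$\gamma=\sqrt\rho$ recover the order $\sqrt\rho$ of \cite{Lu,LL}. The constant
$8000$ has not been optimized.
\end{rem}

\begin{exa}
The lattice $\varphi^4$ potential
\[
U(\varphi)=\frac12\sum_{x\sim y}(\varphi_x-\varphi_y)^2
+\sum_x\big(a\varphi_x^4+b\varphi_x^2\big),\qquad a>0,\ b\in\R,
\]
satisfies $\nabla^2U\ge2b$. Hence \eqref{hyp}--\eqref{ent} hold uniformly in the
volume whenever \eqref{LSI} does. By \cite{BD}, this is the case when the
susceptibility is bounded.
\end{exa}

\subsection{Uniform in $N$ exponential ergodicity for the truncated wave equation}

Equip $\T^2=(\R/2\pi\mathbb Z)^2$ with the normalized Lebesgue measure, and let
$\PP$ have degree $2m\ge4$ and positive leading coefficient. For $N\ge1$, let
$\Pi_N$ be the projection on the frequencies $|k|\le N$, and let $E_N$ be its
range in the real space $L^2(\T^2)$. Gradients on $E_N$ refer to the $L^2$ inner
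product.

Let $\mu_0$ be the centered Gaussian measure with covariance $(1-\Delta)^{-1}$.
Put $u_N=\Pi_Nu$ and $c_N=\sum_{|k|\le N}(1+|k|^2)^{-1}$. For a polynomial $Q$ and
$c\ge0$, its Wick ordering is $Q_c=\e^{-c\partial^2/2}Q$. Define
\[
V_N(u)=\int_{\T^2}\PP_{c_N}(u_N),\qquad
\mu_N=\mathcal Z_N^{-1}\e^{-V_N}\,(\mu_0\circ\Pi_N^{-1}),
\]
where $\mathcal Z_N=\mu_0(\e^{-V_N})$. The truncation of \eqref{SNLW} is the
equation
\begin{equation}\label{Gal}
\partial_t^2u+\partial_tu+(1-\Delta)u+\Pi_N\PP'_{c_N}(u)=\sqrt2\,\Pi_N\xi,
\qquad u(t)\in E_N .
\end{equation}
This is \eqref{Lang} with $\gamma=1$ and
$U=U_N:=\frac12\|u\|_{H^1}^2+V_N+\mathrm{const}$. We denote its semigroup by
$P_t^N$ and its Gibbs measure by $\bar\mu_N$.

\begin{thm}\label{T2}
There are $K\ge\rho>0$, depending only on $\PP$, such that $U_N$ satisfies
{\bf(A)} for every $N\ge1$. In particular, $(P_t^N,\bar\mu_N)$ satisfies
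\eqref{hyp}--\eqref{ent} with a constant $t_*$ that does not depend on $N$.
\end{thm}

\subsection{Exponential ergodicity for the hyperbolic $P(\Phi)_2$ model}

Fix $s>0$ and let $\mathcal H=H^{-s}(\T^2)\times H^{-1-s}(\T^2)$. The measures
$\bar\mu_N$ converge weakly on $\mathcal H$ to the product $\bar\mu$ of the
$P(\Phi)_2$ measure and of spatial white noise. Let $Z^N=(u,\partial_tu)$ be the
stationary solution of \eqref{Gal}.

The stationary solution $Z$ of \eqref{SNLW} is the limit in law of $Z^N$ in
$C([0,T];\mathcal H)$, for every $T$. This is proved in \cite{GKOT} for monomials;
see \cite{T23} for general $\PP$. (The truncated equation in these works also
contains the modes $|k|>N$, which evolve linearly and tend to zero in
$\mathcal H$.) We only use that the finite-dimensional distributions of $Z$ are
limits of those of $Z^N$ along a subsequence. The semigroup of \eqref{SNLW} on
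$L^1(\bar\mu)$ is given by $P_tg(Z_0)=\E[g(Z_t)|Z_0]$.

\begin{thm}\label{T3}
For every polynomial $\PP$ as above, there is $t_*<\infty$ such that the semigroup
of \eqref{SNLW} satisfies \eqref{hyp}, \eqref{L2} and \eqref{ent}. Moreover, for
each $g\in L^2(\bar\mu)$ and $\bar\mu$-almost every initial datum $z$,
\begin{equation}\label{as}
|P_kg(z)-\bar\mu(g)|=O\big(2^{-k/(2t_*)}\big)
\qquad\text{as }k\to\infty,\ k\in\mathbb N .
\end{equation}
\end{thm}

\begin{rem}
By Pinsker's inequality, every initial law of finite relative entropy converges to
$\bar\mu$ exponentially fast in total variation. The torus is fixed throughout. We
make no claim of uniformity in its size, and none about initial laws that are
singular with respect to $\bar\mu$, apart from \eqref{as}.
\end{rem}

\section{Proof of the Main Theorems}\label{sec:proofs}

We begin with the lemma that turns an almost optimal bound into an optimal one.
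Assertion (2) is the argument of \cite{HKMR}, which has its roots in
\cite{Gl,W04}. For assertion (3), compare \cite[Proposition 2.3]{W17}. We include
the short proofs.

\begin{lem}\label{tight}
Let $Q$ be a Markov operator preserving a probability measure $\bar\mu$.
\begin{enumerate}
\item[(1)] If $\|Q\|_{p\to q}\le C$, then $\|Q\|_{r\to rq/p}\le C^{p/r}$ for all
$r\ge p$.
\item[(2)] If $\|Q\|_{2\to4}^4\le17/16$, then $\|Q^2\|_{2\to4}=1$, and
$\|Q^2g\|_2\le\frac12\|g\|_2$ whenever $\bar\mu(g)=0$.
\item[(3)] If $\|Q\|_{2\to q}=1$, then
$\Ent(\nu Q|\bar\mu)\le\frac2q\Ent(\nu|\bar\mu)$ for all $\nu\ll\bar\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) follows from Jensen's inequality $|Qg|^{r/p}\le Q|g|^{r/p}$.

(2) Let $\bar\mu(g)=0$, $\|g\|_2=1$ and $v=\|Qg\|_2^2$. Then
\[
1+6v+v^2\le\tfrac12\big(\|Q(1+g)\|_4^4+\|Q(1-g)\|_4^4\big)\le\tfrac{17}4,
\]
so $v\le\frac12$. Hence $h=Q^2g$ satisfies $\|h\|_2^2\le\frac14$ and
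$\|h\|_4^4\le\frac{17}{64}$. For $c\in\R$ we have $4ch^3\le2c^2h^2+2h^4$, and
therefore
\[
\|Q^2(c+g)\|_4^4\le c^4+8c^2\|h\|_2^2+3\|h\|_4^4\le(c^2+1)^2=\|c+g\|_2^4 .
\]

(3) By truncation and lower semicontinuity, we may assume that the density of
$\nu$ is bounded above and away from zero. The density $h$ of $\nu Q$ then has the
same property. By Jensen's inequality and the entropy inequality,
\[
\Ent(\nu Q|\bar\mu)=\nu(Q\log h)\le\tfrac2q\,\nu\big(\log(Q\sqrt h)^q\big)
\le\tfrac2q\Big(\Ent(\nu|\bar\mu)+\log\|Q\sqrt h\|_q^q\Big).
\]
The last logarithm is nonpositive because $\|\sqrt h\|_2=1$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\subsubsection{A transport inequality for positive tensors}

For $M=I$, the next lemma is the transport proof of the HWI inequality \cite{CE}.
For general $M$, it is an entropic version of the argument in \cite{Se}.

\begin{lem}\label{transport}
Let $D\subset\R^d$ be open and convex, and let $\bm=\e^{-\Psi}\dd z$ be a
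probability measure on $D$ with $\Psi\in C^1(D)$ and
$|z|+|\nabla\Psi|\in L^2(\bm)$. Assume that:
\begin{enumerate}
\item[(i)] there are $\zeta_j\in C_c^\infty(D;[0,1])$ with $\zeta_j\to1$ pointwise
and $\nabla\zeta_j\to0$ in $L^2(\bm)$;
\item[(ii)] $\Psi$ satisfies \eqref{semi} on $D$ for some $K\in\R$ and some
nonnegative $F\in L^1(\bm)$.
\end{enumerate}
Let $\bp,\bq$ be probability measures whose densities with respect to $\bm$ are
bounded above and away from zero. Let $M$ be a bounded measurable field of
symmetric positive definite matrices, and let $b\in L^2(\bp;\R^d)$. Suppose that
\begin{equation}\label{div}
\bp\big(\tr(M\,\nabla\psi)\big)=\bp\big((\nabla\Psi-b)\cdot\psi\big),
\qquad\psi\in C_c^\infty(D;\R^d).
\end{equation}
Then, with $w=\W_2(\bp,\bq)$,
\[
\Ent(\bp|\bm)-\Ent(\bq|\bm)\le
\bp\big(\tr M-d-\log\det M\big)+\|b\|_{L^2(\bp)}\,w+Kw^2+\bp(F).
\]
\end{lem}

\begin{proof}
Let $\nabla\varphi$ be the Brenier map from $\bp$ to $\bq$, and put
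$\eta(z)=z-\nabla\varphi(z)$. Then $\bp(|\eta|^2)=w^2$. Since $\bp$ is equivalent
to the Lebesgue measure on $D$, the convex function $\varphi$ is finite on $D$,
and so $\nabla\varphi$ is locally bounded there. Let $H$ be the Alexandrov Hessian
of $\varphi$.

Let $\varphi_\varepsilon$ be a standard mollification of $\varphi$. On the support
of $\zeta_j$, the gradients $\nabla\varphi_\varepsilon$ are uniformly bounded and
converge a.e.\ to $\nabla\varphi$. The Hessians $\nabla^2\varphi_\varepsilon$ are
nonnegative and converge a.e.\ to $H$. Take
$\psi=\zeta_j(z-\nabla\varphi_\varepsilon)$ in \eqref{div} and let
$\varepsilon\to0$. Fatou's lemma gives
\[
\bp\big(\zeta_j\tr(MH)\big)\le
\bp\big(\zeta_j\tr M+\eta\cdot M\nabla\zeta_j-\zeta_j(\nabla\Psi-b)\cdot\eta\big).
\]
Letting $j\to\infty$ and using (i), we get
\begin{equation}\label{ibp}
\bp\big(\tr(MH)+\nabla\Psi\cdot\eta\big)\le\bp(\tr M)+\|b\|_{L^2(\bp)}\,w .
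\end{equation}

By \cite[Theorem 4.4]{Mc}, the Monge--Amp\`ere equation holds $\bp$-a.e.\ with the
Hessian $H$. In logarithmic form it reads
\[
\log\frac{\dd\bp}{\dd\bm}(z)-\log\frac{\dd\bq}{\dd\bm}(\nabla\varphi(z))
=\Psi(z)-\Psi(\nabla\varphi(z))+\log\det H(z).
\]
By (ii), $\Psi(z)-\Psi(\nabla\varphi(z))\le\nabla\Psi\cdot\eta+K|\eta|^2+F$.
Applying $\log a\le a-1$ to the eigenvalues of $M^{1/2}HM^{1/2}$ gives
\[
\log\det H\le\tr(MH)-d-\log\det M .
\]
We insert these two bounds, integrate with respect to $\bp$, and use \eqref{ibp}.
\end{proof}

\subsubsection{Girsanov's transform}

Fix $T=K^{-1/2}$. Let $\mathbb P$ be the law of the stationary solution
$Z=(X,Y)$ of \eqref{Lang} on $[0,T]$. Recall that $\mathbb P$ is invariant under
the time reversal $(X_t,Y_t)\mapsto(X_{T-t},-Y_{T-t})$.

Let $f,g$ be smooth functions on $\R^{2n}$ with values in a compact subset of
$(0,\infty)$, normalized so that $\bar\mu(fP_Tg)=1$. Set
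\[
\mathbb Q=f(Z_0)g(Z_T)\,\mathbb P,\qquad f_t=P_t^\dagger f,\qquad g_t=P_{T-t}g,
\]
where $P_t^\dagger$ is the adjoint of $P_t$ in $L^2(\bar\mu)$. Under $\mathbb Q$,
the law of $Z_t$ is $\nu_t=f_tg_t\,\bar\mu$. By H\"ormander's theorem, $f_t$ and
$g_t$ are smooth on $(0,T)\times\R^{2n}$.

The process $g_t(Z_t)$ is a bounded $\mathbb P$-martingale, with differential
$\sqrt{2\gamma}\,\nabla_yg_t(Z_t)\cdot\dd W_t$. In particular $\nabla_yg_t(Z_t)$
is square integrable on $[0,T]$. By Girsanov's theorem, there is a
$\mathbb Q$-Brownian motion $\tilde W$ such that
\begin{equation}\label{tilt}
\dd Y_t=\big(-\nabla U(X_t)-\gamma Y_t+2\gamma\nabla_y\log g_t(Z_t)\big)\dd t
+\sqrt{2\gamma}\,\dd\tilde W_t .
\end{equation}
Put $\alpha(t)=\nu_t(\log f_t)$ and $\beta(t)=\nu_t(\log g_t)$. It\^o's formula
gives the first of the following identities, and time reversal gives the second:
\begin{align*}
\beta(t)-\beta(0)&=\gamma\int_0^t\nu_r\big(|\nabla_y\log g_r|^2\big)\dd r,\\
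\alpha(t)-\alpha(T)&=\gamma\int_t^T\nu_r\big(|\nabla_y\log f_r|^2\big)\dd r .
\end{align*}
Define
\begin{gather*}
i(t)=\nu_t\big(|\nabla_y\log f_t|^2+|\nabla_y\log g_t|^2\big),\qquad
J=\gamma\int_0^Ti(t)\,\dd t,\\
S=\alpha(0)+\beta(T)=\Ent(\mathbb Q|\mathbb P).
\end{gather*}
Then $\alpha(T)+\beta(0)=S-J$. Since $\Ent(\nu_t|\bar\mu)=\alpha(t)+\beta(t)$, we
obtain
\begin{equation}\label{balance}
\inf_{t\in[0,T]}\Ent(\nu_t|\bar\mu)\ge S-J,\qquad
\Ent(\nu_0|\bar\mu)+\Ent(\nu_T|\bar\mu)=2S-J .
\end{equation}

\subsubsection{A defective space-time log-Sobolev inequality}

Consider the probability density $\chi(t)=\frac2T\sin^2(\pi t/T)$ on $(0,T)$. The
function $-\log\chi$ is convex, and
\begin{equation}\label{chi}
\chi\le\frac2T,\qquad\frac{(\chi')^2}{\chi}\le\frac{8\pi^2}{T^3}=\frac{8\pi^2K}{T}.
\end{equation}

\begin{lem}\label{stLSI}
Let $A=2000\,(K+\gamma^2)/(\rho\gamma T)$ and $B=\log\mu(\e^{16KF/\rho})$. Then
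\[
\int_0^T\chi(t)\,\Ent(\nu_t|\bar\mu)\,\dd t\le AJ+B .
\]
\end{lem}

\begin{proof}
(Step 1: the space-time tensor.) Let $D=(0,T)\times\R^n$ and
$\Psi(t,x)=-\log\chi(t)+U(x)$, so that $\bm=\chi\,\dd t\otimes\mu$. We check the
hypotheses of Lemma \ref{transport}. The second moment of $\mu$ is finite by
\eqref{LSI}, and $\nabla\Psi\in L^2(\bm)$ by \eqref{chi}. Condition (ii) holds
with the same $K$ and $F$ as for $U$. For (i), multiply a cutoff at distance $1/j$
from $\{0,T\}$ by a cutoff at $|x|=j$. As $\chi$ vanishes quadratically at the
endpoints, $\bm(|\nabla\zeta_j|^2)=O(1/j)$.

Let $q_t$ be the position marginal of $\nu_t$, and let
$\bp=\chi(t)\dd t\,q_t(\dd x)$. The conditional law $\nu_t(\dd y|x)$ has a density
with respect to $\mathcal N(0,I_n)$ which is bounded above and away from zero,
uniformly in $(t,x)$. Denote its mean by $\bar y$ and its covariance matrix by
$\Sigma$. Set
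\begin{gather*}
M=\begin{pmatrix}1&\bar y^\top\\ \bar y&\Sigma+\bar y\bar y^\top\end{pmatrix},
\qquad b=(0,b_1),\\
b_1=\Big(\frac{\chi'}\chi-\gamma\Big)\bar y
+2\gamma\int\nabla_y\log g_t(x,y)\,\nu_t(\dd y|x).
\end{gather*}
Thus $M$ is the conditional second moment of the space-time velocity $(1,Y_t)$.
It is bounded and positive definite.

Given $\psi=(\psi_0,\psi_1)\in C_c^\infty(D;\R\times\R^n)$, apply It\^o's formula
and \eqref{tilt} to
\[
\chi(t)\big(\psi_0(t,X_t)+\psi_1(t,X_t)\cdot Y_t\big).
\]
This process vanishes at $t=0$ and $t=T$. Taking $\mathbb Q$-expectations and
conditioning on $X_t$, we find
\[
0=\bp\Big(\frac{\chi'}\chi\,\psi_0+\tr(M\nabla\psi)-\nabla U\cdot\psi_1
+b_1\cdot\psi_1\Big).
\]
This is \eqref{div}, with $d=n+1$.

(Step 2: bounds on $M$ and $b$.) Let
$h(t)=\int\Ent\big(\nu_t(\cdot|x)\big|\mathcal N(0,I_n)\big)\,q_t(\dd x)$. The
Gaussian log-Sobolev inequality gives
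$h(t)\le\frac12\nu_t(|\nabla_y\log(f_tg_t)|^2)\le i(t)$. Hence
\begin{equation}\label{vel}
\int_0^T\chi h\,\dd t\le\frac{2J}{\gamma T}.
\end{equation}
Since $\det M=\det\Sigma$,
\begin{align*}
\tr M-d-\log\det M&=|\bar y|^2+(\tr\Sigma-n-\log\det\Sigma)\\
&=2\Ent\big(\mathcal N(\bar y,\Sigma)\big|\mathcal N(0,I_n)\big)
\le2\Ent\big(\nu_t(\cdot|x)\big|\mathcal N(0,I_n)\big).
\end{align*}
The inequality holds because Gaussian laws maximize the differential entropy for a
given covariance. In particular $q_t(|\bar y|^2)\le2i(t)$. Together with
\eqref{chi} and \eqref{vel}, this gives
\begin{align}
\bp(\tr M-d-\log\det M)&\le\frac{4J}{\gamma T},\label{Mbd}\\
\|b\|_{L^2(\bp)}^2
\le3\int_0^T\Big(\frac{2(\chi')^2}\chi+2\gamma^2\chi+4\gamma^2\chi\Big)i\,\dd t
&\le\big(48\pi^2K+36\gamma^2\big)\frac J{\gamma T}.\label{bbd}
\end{align}

(Step 3: the target measure.) Let $R_r$ be the symmetric Markov semigroup
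generated by $\Delta-\nabla U\cdot\nabla$ in $L^2(\mu)$. Let $q$ be a probability
measure whose density with respect to $\mu$ is bounded above and away from zero.
The derivative of $\Ent(qR_r|\mu)$ is minus the Fisher information of $qR_r$, and
the $\W_2$-speed of $r\mapsto qR_r$ is at most the square root of this Fisher
information; see \cite[Lemma 2]{OV}. By \eqref{LSI} and the Cauchy--Schwarz
inequality,
\begin{gather*}
\Ent(qR_r|\mu)\le\e^{-2\rho r}\Ent(q|\mu),\\
\W_2(q,qR_r)^2\le r\big(\Ent(q|\mu)-\Ent(qR_r|\mu)\big).
\end{gather*}
Take $r=1/(4K)$ and $\bq=\chi(t)\dd t\,(q_tR_r)(\dd x)$. Put
$\delta=\Ent(\bp|\bm)-\Ent(\bq|\bm)$ and $w=\W_2(\bp,\bq)$. Integrate the last two
inequalities in $t$, coupling $\bp$ and $\bq$ at equal times. Since
$2\rho r\le\frac12$, we get
\begin{equation}\label{target}
\delta\ge\frac\rho{4K}\Ent(\bp|\bm),\qquad w^2\le\frac\delta{4K}.
\end{equation}

(Step 4: conclusion.) We have
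$\|b\|_{L^2(\bp)}w\le\|b\|_{L^2(\bp)}^2/(4K)+Kw^2$. So Lemma \ref{transport} and
\eqref{Mbd}--\eqref{target} yield
\[
\frac\rho{8K}\Ent(\bp|\bm)\le\frac\delta2\le\delta-2Kw^2
\le\Big(4+12\pi^2+\frac{9\gamma^2}K\Big)\frac J{\gamma T}+\bp(F).
\]
The entropy inequality gives $\bp(F)\le\frac\rho{16K}(\Ent(\bp|\bm)+B)$. Therefore
\[
\Ent(\bp|\bm)\le\big(1960K+144\gamma^2\big)\frac J{\rho\gamma T}+B .
\]
Finally, $\int\chi\,\Ent(\nu_t|\bar\mu)\dd t=\Ent(\bp|\bm)+\int\chi h\,\dd t$. The
claim follows from \eqref{vel} and $\rho\le K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(Step 1: hyperboundedness.) Lemma \ref{stLSI} and the first part of
\eqref{balance} give $S\le(A+1)J+B$. Let $p=2-\frac1{A+1}$. The second part of
\eqref{balance} then gives
\[
\Ent(\nu_0|\bar\mu)+\Ent(\nu_T|\bar\mu)\le pS+\frac B{A+1}.
\]
On the other hand, the entropy inequality shows that
\[
S=\nu_0(\log f)+\nu_T(\log g)
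\le\log\big(\|f\|_p\|g\|_p\big)
+\frac{\Ent(\nu_0|\bar\mu)+\Ent(\nu_T|\bar\mu)}p .
\]
As $S$ is finite and $p(A+1)=2A+1$, we conclude that
\[
\bar\mu(fP_Tg)=1\le\e^{B/(2A+1)}\|f\|_p\|g\|_p .
\]
By homogeneity, density and positivity of $P_T$, this means that
$\|P_T\|_{p\to p'}\le\e^{B/(2A+1)}$. Here $p'$ is the conjugate exponent of $p$,
and $p'/p=1+1/A$.

(Step 2: a norm close to one.) Note that $A\ge1$, because $K\ge\rho$ and
$K+\gamma^2\ge2\gamma\sqrt K$. By Lemma \ref{tight}(1),
$\|P_T\|_{r\to(1+1/A)r}\le\e^{B/(2A+1)}$ for all $r\ge2$. Let $k=\lceil A\rceil$.
Then $(1+1/A)^k\ge2$ and $k\le2A$, so \eqref{rare} gives
\[
\|P_{kT}\|_{2\to4}^4\le\e^{4B}\le1.01^4<\tfrac{17}{16}.
\]

(Step 3: hypercontractivity.) We have $2kT\le4AT=t_*$. By Lemma \ref{tight}(2),
$\|P_{t_*}\|_{2\to4}=1$, and $P_{t_*}$ contracts centered functions in $L^2$ by a
factor $\frac12$. Iterating the latter bound gives \eqref{L2}. By Lemma
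\ref{tight}(1), $\|P_{t_*}\|_{r\to2r}=1$ for all $r\ge2$, which gives \eqref{hyp}.
Lemma \ref{tight}(3) then gives \eqref{ent}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

In this subsection, the constants $C,c,C_1,C_2,\kappa$ are positive and depend
only on $\PP$. In particular they do not depend on $N$. The values of $C$ and $c$
may change from line to line. The potential $U_N$ is a coercive polynomial on
$E_N$, so the qualitative assumptions of Theorem \ref{T1} hold.

\subsubsection{Uniform in $N$ semiconvexity outside a rare set}

We adapt Nelson's lower bound \cite{Ne} from the potential to its Taylor
remainder. Let $\epsilon=1/(2m)$, and let $\|\cdot\|_{-\epsilon}$ be the norm of
the Besov space $B^{-\epsilon}_{\infty,\infty}(\T^2)$. For $1\le R\le N$ and
$0\le k\le2m$, set
\[
w_{k,R}=\PP^{(k)}_{c_N}(u_N)-\PP^{(k)}_{c_R}(u_R).
\]
Note that $w_{2m,R}=0$ and $w_{k,N}=0$.

\begin{lem}\label{wick}
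Let $\theta=\epsilon/(8m)$. For all $r\ge4/\epsilon$,
\[
\mu_0\big(\|w_{k,R}\|_{-\epsilon}^r\big)^{1/r}\le Cr^mR^{-\theta}.
\]
\end{lem}

\begin{proof}
This estimate is classical. By linearity, it suffices to treat the difference $w$
of the Wick powers of order $j$ of $u_N$ and $u_R$, where $1\le j\le2m$. Write
$\langle l\rangle=(1+|l|^2)^{1/2}$. The Fourier coefficients of $w$ are
uncorrelated, and Wick's formula gives
\begin{align*}
\mu_0\big(|\hat w(l)|^2\big)
&\le j!\sum_{\substack{l_1+\dots+l_j=l\\ \max_i|l_i|>R}}\ \prod_i\langle l_i\rangle^{-2}\\
&\le j!\,R^{-2\theta}\sum_{l_1+\dots+l_j=l}\ \prod_i\langle l_i\rangle^{-2+2\theta}
\le CR^{-2\theta}\langle l\rangle^{-2+2j\theta}.
\end{align*}
Since $2j\theta<\epsilon$, the variance of $(1-\Delta)^{-\epsilon/4}w(x)$ is at
most $CR^{-2\theta}$ for every $x$. By Gaussian hypercontractivity, its
$L^r(\mu_0)$ norm is at most $Cr^mR^{-\theta}$. We integrate in $x$ and use the
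embedding $W^{-\epsilon/2,4/\epsilon}\subset B^{-\epsilon}_{\infty,\infty}$.
\end{proof}

\begin{lem}\label{pair}
For smooth $w,h$ on $\T^2$ and $2\le k\le2m-1$,
\[
\Big|\int wh^k\Big|\le C_1\|w\|_{-\epsilon}\big(\|h\|_{H^1}^2+\|h\|_{L^{2m}}^{2m}\big).
\]
\end{lem}

\begin{proof}
We use Besov duality, the embedding
$B^{2\epsilon}_{1,\infty}\subset B^\epsilon_{1,1}$, and the characterization of
$B^{2\epsilon}_{1,\infty}$ by finite differences \cite[Chapter 2]{BCD}. They give
\[
\Big|\int wh^k\Big|\le C\|w\|_{-\epsilon}
\Big(\|h^k\|_{L^1}+\sup_{y\ne0}|y|^{-2\epsilon}\|h^k(\cdot+y)-h^k\|_{L^1}\Big).
\]
Let $a=h(x+y)$, $a'=h(x)$ and $v=\max(|a|,|a'|)$. By Young's inequality,
\[
\frac{|a^k-a'^k|}{|y|^{2\epsilon}}
\le2k\Big(\frac{|a-a'|}{|y|}\Big)^{2\epsilon}v^{k-2\epsilon}
\le2k\Big(\frac{|a-a'|^2}{|y|^2}+v^{\frac{k-2\epsilon}{1-\epsilon}}\Big).
\]
The last exponent belongs to $[2,2m]$, because $2\le k\le2m-1$ and
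$2m\epsilon=1$. So the last term is at most $v^2+v^{2m}$. Similarly
$|h|^k\le h^2+h^{2m}$. It remains to integrate in $x$ and use
$\|h(\cdot+y)-h\|_{L^2}\le|y|\,\|\nabla h\|_{L^2}$.
\end{proof}

\begin{lem}\label{conv}
There is a measurable function $\ell=\ell_N:E_N\to\{1,2,\dots\}$ such that, for
all $u,h\in E_N$,
\begin{equation}\label{Breg}
U_N(u+h)-U_N(u)-\nabla U_N(u)\cdot h
\ge\kappa\|h\|_{L^2}^{2m}-C_2\,\ell(u)^{m-1}\|h\|_{L^2}^2 ,
\end{equation}
and
\begin{equation}\label{mom}
\sup_N\mu_N\big(\e^{a\ell^b}\big)<\infty\qquad\text{for all }a,b>0 .
\end{equation}
Moreover, $c\le\mathcal Z_N\le C$ and $\mu_0(\e^{-2V_N})\le C$.
\end{lem}

\begin{proof}
(Step 1: a scalar inequality.) Let $v\ge0$. Apart from its leading term,
$\PP''_v(a)$ is a fixed linear combination of monomials $v^ia^j$ with
$2i+j\le2m-2$ and $j<2m-2$. Young's inequality therefore gives
$\PP_v''(a)\ge c\,a^{2m-2}-C(1+v)^{m-1}$. In the same way,
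$\PP_v(a)\ge-C(1+v)^m$. Since
$\inf_{a\in\R}\int_0^1(1-s)(a+s)^{2m-2}\dd s>0$, Taylor's formula yields, for some
$\kappa>0$ and all $a,h\in\R$,
\begin{equation}\label{scalar}
\sum_{k=2}^{2m}\frac{\PP_v^{(k)}(a)}{k!}h^k
=h^2\int_0^1(1-s)\PP_v''(a+sh)\,\dd s\ge2\kappa h^{2m}-C(1+v)^{m-1}h^2 .
\end{equation}

(Step 2: the random scale.) Let $\ell(u)$ be the smallest integer $\ell\ge1$ such
that $R=\min(2^\ell,N)$ satisfies
\[
C_1\sum_{k=0}^{2m-1}\|w_{k,R}\|_{-\epsilon}\le\min\big(\tfrac12,\kappa\big).
\]
It is finite because $w_{k,N}=0$. For this $R$ we have $c_R\le C\ell(u)$. The
left-hand side of \eqref{Breg} equals
\[
\frac12\|h\|_{H^1}^2+\sum_{k=2}^{2m}\frac1{k!}\int\PP^{(k)}_{c_R}(u_R)\,h^k
+\sum_{k=2}^{2m-1}\frac1{k!}\int w_{k,R}\,h^k .
\]
We bound the first sum by \eqref{scalar}. By Lemma \ref{pair}, the second sum is
at least $-\frac12\|h\|_{H^1}^2-\kappa\|h\|_{L^{2m}}^{2m}$. As
$\|h\|_{L^{2m}}\ge\|h\|_{L^2}$, this proves \eqref{Breg}. We also obtain
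\begin{equation}\label{Nelson}
V_N=\int\PP_{c_R}(u_R)+\int w_{0,R}\ge-C\ell^m .
\end{equation}

(Step 3: tails.) Lemma \ref{wick} and Markov's inequality give
$\mu_0(\ell>j)\le(Cr^m2^{-\theta j})^r$ for all $r\ge4/\epsilon$. For large $j$,
choose $r$ so that $Cr^m2^{-\theta j}=\e^{-1}$. This yields
\[
\mu_0(\ell>j)\le C\exp\big(-c\,2^{\theta j/m}\big),\qquad j\ge1 .
\]
Hence \eqref{mom} holds with $\mu_0$ in place of $\mu_N$. By \eqref{Nelson},
$\mu_0(\e^{-2V_N})\le C$, and so $\mathcal Z_N\le C$. By Jensen's inequality,
$\mathcal Z_N\ge\e^{-\mu_0(V_N)}=\e^{-\PP(0)}$. The Cauchy--Schwarz inequality now
gives \eqref{mom}.
\end{proof}

\subsubsection{Uniform in $N$ log-Sobolev inequality}

Log-Sobolev inequalities for the quartic model with a lattice cutoff are proved in
\cite{BD}. We need one for general $\PP$ with the Fourier cutoff. We derive it by
the standard combination of a defective inequality and a weak Poincar\'e
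inequality; see \cite{RW}.

\begin{lem}\label{unifLSI}
The measures $\mu_N$ satisfy \eqref{LSI} with a constant $\rho>0$ independent of
$N$.
\end{lem}

\begin{proof}
Throughout, $f$ is bounded and Lipschitz, and
$\mathcal E(f)=\mu_N(|\nabla f|^2)$.

(Step 1: a defective inequality.) By \eqref{Breg} and Young's inequality, $U_N$
satisfies \eqref{semi} with $K=-1$ and $F=C\ell^m$. Suppose first that
$\inf f>0$ and $\mu_N(f^2)=1$. Apply Lemma \ref{transport} with
\[
D=E_N,\quad\bm=\bq=\mu_N,\quad\bp=f^2\mu_N,\quad M=I,\quad b=\nabla\log f^2 .
\]
Here \eqref{div} is an integration by parts. We get
\[
\Ent(\bp|\mu_N)\le2\sqrt{\mathcal E(f)}\,w-w^2+\bp(F)
\le\mathcal E(f)+\tfrac12\Ent(\bp|\mu_N)+\tfrac12\log\mu_N(\e^{2F}).
\]
For general $f$, we use $(f^2+\varepsilon)^{1/2}$ and let $\varepsilon\to0$. In
view of \eqref{mom}, this proves
\begin{equation}\label{def}
\mu_N(f^2\log f^2)\le2\mathcal E(f)+C\qquad\text{whenever }\mu_N(f^2)=1 .
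\end{equation}

(Step 2: a weak Poincar\'e inequality.) Let $|f|\le L$ and $a\ge1$. The density of
$\mu_N$ is bounded in $L^2(\mu_0)$, so
\[
\Var_{\mu_N}(f)\le C\mu_0\big((f-\mu_0(f))^4\big)^{1/2}\le CL\,\Var_{\mu_0}(f)^{1/2}.
\]
Lemma \ref{wick} with $R=1$ shows that
$\mu_0(V_N^2+\|\nabla V_N\|_{H^{-1}}^2)\le C$. Let $\zeta=\min(1,(2-V_N/a)_+)$.
Then $\zeta=1$ on $\{V_N\le a\}$ and $\zeta=0$ on $\{V_N\ge2a\}$. Apply the
Gaussian Poincar\'e inequality
$\Var_{\mu_0}(\phi)\le\mu_0(\|\nabla\phi\|_{H^{-1}}^2)$ to $\phi=\zeta f$. This
gives
\begin{align*}
\Var_{\mu_0}(f)^{1/2}
&\le\mu_0\big(\zeta^2|\nabla f|^2\big)^{1/2}
+\frac La\,\mu_0\big(\|\nabla V_N\|_{H^{-1}}^2\big)^{1/2}+L\,\mu_0(V_N>a)^{1/2}\\
&\le C\e^a\sqrt{\mathcal E(f)}+CL/a .
\end{align*}
Therefore
\begin{equation}\label{weak}
\Var_{\mu_N}(f)\le CL\e^a\sqrt{\mathcal E(f)}+CL^2/a .
\end{equation}

(Step 3: tightening.) Suppose that $f$ has median $0$ under $\mu_N$, that
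$\mu_N(f^2)=1$, and that $\mathcal E(f)\le1$. By \eqref{def}, there is $L$
depending only on $\PP$ such that $\mu_N(f^21_{\{|f|>L\}})\le\frac12$. The
truncation $f_L$ of $f$ at the levels $\pm L$ also has median $0$. Hence
$\Var_{\mu_N}(f_L)\ge\frac12\mu_N(f_L^2)\ge\frac14$.

Apply \eqref{weak} to $f_L$, with $a$ so large that $CL^2/a\le\frac18$. We obtain
$\mathcal E(f)\ge\mathcal E(f_L)\ge c$. By homogeneity, $\mu_N$ satisfies a
Poincar\'e inequality with a constant independent of $N$. Together with
\eqref{def}, this implies \eqref{LSI} with a constant independent of $N$, by
\cite[Proposition 5.1.3]{BGL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\rho$ be given by Lemma \ref{unifLSI}, and let $\Lambda=C_2\ell^{m-1}$. For
all $s\ge0$ we have $\kappa s^m-\Lambda s\ge-C\ell^m$. So \eqref{Breg} implies
\eqref{semi} for every $K>0$, with
\[
F=C\ell^m\,1_{\{\Lambda>K\}} .
\]
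On $\{\Lambda>K\}$ we have $KF\le C\ell^{2m-1}$. The Cauchy--Schwarz inequality
gives
\[
\mu_N\big(\e^{16KF/\rho}\big)
\le1+\mu_N\big(\e^{C\ell^{2m-1}/\rho}\big)^{1/2}\,\mu_N(\Lambda>K)^{1/2}.
\]
By \eqref{mom}, the right-hand side tends to $1$ as $K\to\infty$, uniformly in
$N$. Thus \eqref{rare} holds for some $K\ge\rho$ independent of $N$, and Theorem
\ref{T1} applies.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Let $t_*$ be given by Theorem \ref{T2}. Fix $t\ge0$, and put
$j=\lfloor t/t_*\rfloor$, $q=2^{j+1}$ and $q'=q/(q-1)$. For bounded continuous
functions $f,g$ on $\mathcal H$, Theorem \ref{T2} gives
\begin{align*}
\big|\E[f(Z_0^N)g(Z_t^N)]\big|&\le\|f\|_{L^{q'}(\bar\mu_N)}\|g\|_{L^2(\bar\mu_N)},\\
\big|\mathrm{Cov}\big(f(Z_0^N),g(Z_t^N)\big)\big|
&\le2^{-j}\,\Var_{\bar\mu_N}(f)^{1/2}\,\Var_{\bar\mu_N}(g)^{1/2}.
\end{align*}
Both sides of these inequalities converge when $(Z_0^N,Z_t^N)$ converges in law to
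$(Z_0,Z_t)$. Bounded continuous functions are dense in $L^r(\bar\mu)$ for
$1\le r<\infty$, so the limiting inequalities give \eqref{hyp} and \eqref{L2}.
Lemma \ref{tight}(3) gives \eqref{ent}.

Finally, \eqref{L2} implies that
$\sum_{k\ge1}2^{k/t_*}\|P_kg-\bar\mu(g)\|_2^2<\infty$. Hence the series
$\sum_{k\ge1}2^{k/t_*}|P_kg(z)-\bar\mu(g)|^2$ converges for $\bar\mu$-almost every
$z$, which proves \eqref{as}. \qed

\end{document}
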